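# Size estimation beyond the ε⁻² barrier: DNF counting, matrix chains and transitive closure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical size estimators of Karp, Luby and Madras (for DNF formulas) and of Cohen (for transitive closures) take time proportional to the input size times $\varepsilon^{-2}$. We improve both by polynomial factors. For a DNF with $m$ terms and total length $N$, we approximate the number of solutions within $1\pm\varepsilon$ in time $\tilde O(N+m/\varepsilon+1/\varepsilon^2)$. A second algorithm takes time $\tilde O(N+\varepsilon^{-O(\log\log(1/\varepsilon))})$, so the cost of accuracy becomes additive. For the transitive closure of a graph with $m$ edges, or a product of any number of Boolean matrices with $m$ nonzeros in total, we obtain time $O(m/\varepsilon)$. This is nearly optimal among label-propagation algorithms.

## 1. Introduction

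The support of a product of two Boolean matrices is a union of product sets $A_j\times C_j$. Amossen, Campagna and Pagh [1] estimate its size $z$ in linear time whenever $\varepsilon>4z^{-1/4}$. They use a structured pairwise independent hash function, so that each set does not have to pay for all $\varepsilon^{-2}$ samples. They ask whether their result extends to more than two matrices and to transitive closure.

The underlying question is when $\varepsilon^{-2}$ must multiply the input size. We study it for their two problems and for the standard high-dimensional union of product sets: the solution set of a DNF formula.

### Previous results

**DNF counting.** Consider a DNF with $n$ variables, $m$ terms and $N$ literal occurrences.

- Karp, Luby and Madras [2] gave an $O(mn/\varepsilon^2)$-time approximation scheme in 1989.
- The best bound I know is $O(N/\varepsilon^2)$, due to Burkhardt, Harris and Schmitt [3].
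- The bounds for hashing-based and streaming counters [4, 5, 6] also charge at least $\varepsilon^{-2}$ per term.
- Bringmann, Larsen, Nusser, Rotenberg and Wang [7] proved that $\Omega(m/\varepsilon^2)$ queries are necessary when $m$ sets are accessed only by size, sampling and membership queries. For boxes in constant dimension $d$ they obtained time $O((m+\varepsilon^{-2})\log^{2d+1}m)$. This does not help for DNFs, where $d=n$.

**Transitive closure and matrix chains.** Cohen's bound is $O(m/\varepsilon^2)$ [8]. For two matrices there is the improvement [1]. Woodruff and Zhang [9] obtained a $1/\varepsilon$ dependence for the communication cost of the two-matrix problem.

### New results

Throughout, $0<\varepsilon\le 1/4$, logarithms are binary, and $\tilde O$ hides a fixed power of $\log(\text{input size}/\varepsilon)$. To *estimate* a number means to output a $(1\pm\varepsilon)$-approximation with probability at least $2/3$.

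**Theorem 1.** The number of solutions of a DNF can be estimated in time
$$\tilde O\big(N+m/\varepsilon+1/\varepsilon^2\big).$$

There is no restriction on the widths of the terms or on the density of solutions. To my knowledge this is the first polynomial improvement of the $m/\varepsilon^2$ bound of [2]. For example, with polylogarithmic widths and $\varepsilon=1/m$, the time drops from $\tilde O(m^3)$ to $\tilde O(m^2)$.

No fixed power of $1/\varepsilon$ needs to multiply $m$:

**Theorem 2.** For every $\delta$ with $1/\log(1/\varepsilon)\le\delta\le1/2$, the number of solutions of a DNF can be estimated in time
$$\tilde O\big(N+m\,\varepsilon^{-\delta}+\varepsilon^{-O(\log(1/\delta))}\big).$$
In particular, time $\tilde O(N+\varepsilon^{-O(\log\log(1/\varepsilon))})$ suffices.

Thus the time is $\tilde O(N)$ for all $\varepsilon\ge N^{-c/\log\log N}$, where $c>0$ is an absolute constant. The earlier bounds are $\tilde O(N)$ only for $\varepsilon\ge1/\mathrm{polylog}\,N$. For $\varepsilon=N^{-\gamma}$ with small $\gamma$, the exponent of $N$ falls from $1+2\gamma$ to $1+2^{-\Omega(1/\gamma)}$.

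**Theorem 3.** Let $X,Y$ be vertex sets in a directed graph with $m$ edges and $O(m)$ vertices. The number of pairs $(x,y)\in X\times Y$ such that $x$ reaches $y$ can be estimated in time $O(m/\varepsilon)$.

Taking $X$ and $Y$ to be all vertices gives the transitive closure. A layered graph gives a product of any number of Boolean matrices. Proposition 9 gives two lower bounds, which indicate that polynomially small error in linear time, as in [1], does not extend to general graphs.

### The main idea

Sample assignments with a random affine hash function over $\mathbb F_2$, and hash the sampled solutions into a table with about $\varepsilon^{-2}$ cells. Each term becomes an affine subspace of the table. Either that subspace or its dual has at most about $1/\varepsilon$ elements. We enumerate the smaller one, and a single Walsh–Hadamard transform combines all the duals.

Sections 2–4 turn this into Theorem 1. Section 5 adds a fast sparsification algorithm and proves Theorem 2. Section 6 treats graphs.

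### Notation

A term is a consistent set of literals. We assume that the terms of the input $F$ are nonempty and that every variable occurs, so $m,n\le N$.

For a family $A$ of terms, $U(A)$ is the set of assignments satisfying some term of $A$. We write $\mu(E)$ for the uniform measure of $E\subseteq\{0,1\}^n$, and abbreviate $\mu(A)=\mu(U(A))$ and $\mu(T)=2^{-|T|}$. The goal is to estimate $\mu:=\mu(F)$.

Let $d(T,T')=|T\triangle T'|$. Since $|T\cup T'|=(|T|+|T'|+d(T,T'))/2$,
$$\mu(T\wedge T')\le 2^{-d(T,T')/2}\max\{\mu(T),\mu(T')\}.\tag{1}$$

We use one earlier counting result. The main algorithm of [3] takes expected time $O(N\log(2m)/\varepsilon^2)$ for any constant failure probability. Hence in time $\tilde O(N)$ we can find $\hat\mu$ such that, with probability at least $0.99$,
$$\mu/2\le\hat\mu\le2\mu.\tag{2}$$

## 2. Computing a union of affine subspaces

A *flat* is a nonempty affine subspace over $\mathbb F_2$, given by a point and a basis.

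**Lemma 4.** Given flats $V_1,\dots,V_t\subseteq\mathbb F_2^r$ and an integer $K\ge2$, there is an algorithm with running time
$$\Big(K+\sum_j\min\{|V_j|,\sqrt K\}\Big)\cdot\mathrm{poly}(r,\log K,\log t)$$
that outputs $\bigcup_jV_j$ with probability at least $0.99$, provided the union has at most $K$ points.

The proof combines the Poisson summation formula, familiar from the MacWilliams identities, with standard sparse recovery. Related uses of hashing followed by a Fourier transform appear in [10, 11].

*Proof.* Let $b=\lceil\log K\rceil+3$. We first show how to compute, for any linear map $\pi:\mathbb F_2^r\to\mathbb F_2^b$, the whole table
$$G_\pi(y)=\sum_j|\{v\in V_j:\pi(v)=y\}|.$$

By Gaussian elimination write $\pi(V_j)=y_0+W$, where $W$ is a linear subspace of dimension $k$. The contribution of $V_j$ to $G_\pi$ is $2^{\dim V_j-k}\,\mathbf 1_{y_0+W}$.

If $k\le b/2$, add this contribution directly to a first table. Otherwise use
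$$\mathbf 1_{y_0+W}(y)=2^{k-b}\sum_{\xi\in W^\perp}(-1)^{\xi\cdot y_0}(-1)^{\xi\cdot y},$$
and add the $2^{b-k}$ Fourier coefficients of the contribution to a second table. In either case we touch at most $\min\{|V_j|,2^{b/2}\}$ cells.

After all flats are processed, apply a fast Walsh–Hadamard transform to the second table and add it to the first. This takes $O(b2^b)$ operations and gives $G_\pi$ exactly. After scaling by $2^b$, all numbers are integers of $O(r+b+\log t)$ bits.

To recover the union, choose a uniformly random linear map $h:\mathbb F_2^r\to\mathbb F_2^{b-1}$. For each $i\in[r]$, compute $G_{\pi_i}$ for $\pi_i(v)=(h(v),v_i)$. A bucket $h^{-1}(y)$ contains exactly one point of the union if and only if, for every $i$, exactly one of $G_{\pi_i}(y,0)$ and $G_{\pi_i}(y,1)$ is nonzero. In that case these entries spell out the point, and we report it.

No false point is reported. Since $2^{b-1}\ge4K$, each point of the union is alone in its bucket with probability at least $3/4$. So $\lceil\log(100K)\rceil$ independent repetitions find all points with probability at least $0.99$. ∎

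## 3. Splitting the formula into clusters

Intersecting a wide term with a random affine subspace requires solving a large linear system. To avoid this, we reduce to clusters of terms that differ in only polylogarithmically many literals. The construction uses shifted grids, as in Chan [12].

**Lemma 5.** Let $\kappa=\lceil\log(100m^2)\rceil$. In time $\tilde O(N)$ we can compute at most $m$ pairs of families $B_c\subseteq A_c\subseteq F$, called clusters, with the following properties.

1. Each term belongs to at most $\kappa+1$ of the $A_c$.
2. With probability at least $0.99$, any two terms in a common $A_c$ are at distance at most $R$, where $R=O(\log^4(m/\varepsilon))$.
3. $\sum_c\mu(A_c)\le(\kappa+2)\mu$.
4. The number $\mu^*=\sum_c\mu\big(U(A_c)\setminus U(B_c)\big)$ satisfies $|\mu^*-\mu|\le\varepsilon\mu/2$.

*Proof.* Put $L=2\lceil\log(2m^3/\varepsilon)\rceil$, $W=5L(\kappa+1)$ and $R=36W^2$. Give each literal an independent uniform vector in $\{-1,1\}^\kappa$. Let $\phi(T)$ be the sum of the vectors of the literals of $T$. Then always
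$$\|\phi(T)-\phi(T')\|_\infty\le d(T,T').$$

For $s=0,\dots,\kappa$, grid $s$ partitions $\mathbb R^\kappa$ into half-open cubes of side $W$. Its walls lie at the coordinates congruent to $5Ls$ modulo $W$. The *depth* of $T$ in grid $s$ is the distance from $\phi(T)$ to the nearest wall.

Each of the $\kappa$ coordinates of $\phi(T)$ is within $2L$ of a wall of at most one grid. So $T$ has depth greater than $2L$ in some grid. Call the least such $s$ the *level* of $T$.

Create a cluster $c$ for each grid $s$ and each of its cells that contains a term of level $s$. Let $A_c$ consist of the terms in this cell that have depth greater than $L$ in grid $s$ and level at most $s$. Let $B_c$ consist of the terms of $A_c$ of level less than $s$. There are at most $m$ clusters, and property 1 holds.

For property 2, suppose $d(T,T')=t>R$. Each coordinate of $\phi(T)-\phi(T')$ is a sum of $t$ independent signs. It lies in $[-W,W]$ with probability at most $(2W+1)/\sqrt t\le1/2$. So $T$ and $T'$ share a cell in some grid with probability at most $2^{-\kappa}$. Take a union bound over pairs.

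For the remaining properties, call $x\in U(F)$ *bad* if it satisfies two terms at distance greater than $L$, and *good* otherwise. By (1), the bad assignments have measure
$$\beta\le m^22^{-L/2}\mu\le\varepsilon\mu/(2m).$$

Let $x$ be good. The terms it satisfies have images within $L$ of one another. Points of depth greater than $L$ in different cells of one grid are more than $2L$ apart. So $x$ lies in $U(A_c)$ for at most one cluster of each grid. Therefore $\sum_c\mu(A_c)\le(\kappa+1)\mu+m\beta$, which gives property 3.

Finally, we claim that a good $x$ lies in $U(A_c)\setminus U(B_c)$ for exactly one $c$. Let $T$ be a term of least level satisfied by $x$, and let $s$ be its level.

- The cluster of $T$ in grid $s$ counts $x$. No other cluster of grid $s$ does, by the previous paragraph.
- No cluster of an earlier grid counts $x$, because all its terms have level less than $s$.
- Suppose a cluster $c'$ of a grid $s'>s$ counts $x$. Then $x$ satisfies some $T'\in A_{c'}$ of level exactly $s'$, and $T'$ has depth greater than $2L$ in that grid. So $T$ lies in the same cell, at depth greater than $L$. Thus $T\in B_{c'}$, a contradiction.

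Each bad assignment is counted between $0$ and $m$ times. Hence $|\mu^*-\mu|\le m\beta\le\varepsilon\mu/2$. ∎

## 4. Proof of Theorem 1

We prove a sharper bound, which Section 5 also needs.

**Proposition 6.** There is an algorithm that, with probability at least $0.9$, outputs a $(1\pm\varepsilon)$-approximation of $\mu$ within time
$$\tilde O\Big(N+\frac1{\varepsilon^2}+\sum_{T\in F}\min\Big\{\frac1\varepsilon,\ \frac{\mu(T)}{\varepsilon^2\mu}\Big\}\Big).$$

Theorem 1 follows by bounding the sum by $m/\varepsilon$ and stopping the algorithm at the resulting time limit.

*Proof.* Compute $\hat\mu$ and the clusters. Assume that (2) and property 2 of Lemma 5 hold. Let $\rho$ be the power of two with $1600/\varepsilon^2\le\rho\hat\mu<3200/\varepsilon^2$. Then
$$800/\varepsilon^2\le\rho\mu\le6400/\varepsilon^2.$$

**The sample.** The following construction is made independently for each cluster $c$. Fix a term $T_0\in A_c$. Let $I$ be its set of variables and $J$ the set of all other variables. Rename truth values so that $T_0$ says $x_I=0$.

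Write $\rho=2^{|I|+a-b}$, where $a,b\ge0$ are integers and at least one is zero. Since $\rho2^{-|I|}=\rho\mu(T_0)\le\rho\mu$, we have $a=O(\log(1/\varepsilon))$. Since $\rho\ge1$, we have $b\le|T_0|$.

A *seed* is an element $\sigma=(y,u)$ of $\Sigma_c=\mathbb F_2^I\times\mathbb F_2^a$. Choose independent uniformly random affine maps
$$g:\Sigma_c\to\mathbb F_2^J,\qquad h:\Sigma_c\to\mathbb F_2^b.$$
The seed $\sigma$ represents the assignment $x(\sigma)=(y,g(\sigma))$. For $E\subseteq\{0,1\}^n$ define
$$P_c(E)=\{\sigma\in\Sigma_c:\ h(\sigma)=0,\ x(\sigma)\in E\}.$$
The values of $(g,h)$ at distinct seeds are uniform and pairwise independent. Consequently
$$\mathbb E|P_c(E)|=2^{|I|+a-b}\mu(E)=\rho\mu(E),\qquad \operatorname{Var}|P_c(E)|\le\rho\mu(E).\tag{3}$$

**The estimator.** Treat seeds of different clusters as distinct, and let
$$P=\bigsqcup_cP_c(U(A_c)),\qquad P'=\bigsqcup_cP_c(U(B_c)).$$
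The output is $(|P|-|P'|)/\rho$. We have
$$|P|-|P'|=\sum_c\big|P_c\big(U(A_c)\setminus U(B_c)\big)\big|.$$
By (3), this has mean $\rho\mu^*$ and variance at most $\rho\mu^*\le2\rho\mu$. By Chebyshev's inequality, it deviates from its mean by more than $\varepsilon\rho\mu/2$ with probability at most $8/(\varepsilon^2\rho\mu)\le0.01$. Together with property 4, this proves accuracy. It remains to compute $|P|$ and $|P'|$.

**Fingerprints.** Let $K=\lceil200(\kappa+2)\rho\hat\mu\rceil=\tilde O(\varepsilon^{-2})$. By (3), property 3 and Markov's inequality, $|P|\le K$ with probability at least $0.99$.

Let $r=\lceil\log(100K^2)\rceil$, and choose independent uniformly random affine maps $f_c:\Sigma_c\to\mathbb F_2^r$. Two distinct seeds, from the same or different clusters, get the same fingerprint with probability $2^{-r}$. So if $|P|\le K$, the fingerprints are distinct on $P\supseteq P'$ with probability at least $0.99$.

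**Each term gives a flat.** For $T\in A_c$, the set $P_c(U(\{T\}))$ is the solution set of a system of affine equations in $\sigma$.

- The literals of $T\cap T_0$ force the corresponding coordinates of $y$ to zero. This leaves $|T_0\setminus T|+a\le R+a$ unknowns.
- Each of the at most $R$ literals of $T\setminus T_0$ gives one equation.
- The condition $h(\sigma)=0$ gives $b\le|T|+R$ equations.

The number of unknowns is polylogarithmic. So in time $\tilde O(|T|)$, Gaussian elimination either finds that the set is empty or describes the flat
$$V_{c,T}=f_c\big(P_c(U(\{T\}))\big)\subseteq\mathbb F_2^r.$$
We never write out $g$, $h$ or $f_c$ in full. Each coefficient is drawn when first needed and stored in a dictionary. By property 1, the total time is $\tilde O(N)$.

**Counting.** Apply Lemma 4 to the nonempty $V_{c,T}$, over all $c$ and all $T\in A_c$. Their union has $|P|$ points. Apply it again with $T\in B_c$ to obtain $|P'|$. By (3),
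$$\mathbb E\min\{|V_{c,T}|,\sqrt K\}\le\min\{\rho\mu(T),\sqrt K\}.$$
Property 1 and Markov's inequality now give the stated running time with probability at least $0.99$.

We have excluded eight events, each of probability at most $0.01$. ∎

**Weighted formulas of bounded width.** Suppose the variables are independent, their probabilities have $b$ binary digits, and every term has width at most $w$. Replace each variable by a comparison of a uniform $b$-bit integer with a constant. Each literal becomes a union of at most $b$ subcubes, so we get an unweighted DNF with at most $b^wm$ terms.

For constant $w$ and polylogarithmic $b$, Theorem 1 therefore estimates the probability of the formula in time $\tilde O(m/\varepsilon+\varepsilon^{-2})$. This covers the lineage of any fixed union of conjunctive queries over a tuple-independent probabilistic database.

## 5. Making the cost of accuracy additive

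In Proposition 6, a term with $\mu(T)=O(\varepsilon^2\mu)$ adds only $O(1)$ to the sum. We now reduce the number of the other terms.

### 5.1 Sparsification by removing duplicates

Lovett, Wu and Zhang [13], improving on Gopalan, Meka and Reingold [14], proved that a width-$w$ DNF is $\eta$-approximated by $(2+\frac1w\log\frac1\eta)^{O(w)}$ of its terms. They keep the terms most likely to be the first one satisfied. We need to find suitable terms without estimating those probabilities.

The next lemma does this by hashing. Inequality (4) below plays the role of the bridging lemma of [13], but its proof does not use hypercontractivity.

**Lemma 7.** Let $G$ be a list of terms of width at most $w$, where $w\ge1$. Let $q\ge2$ be an integer and $0<\eta<1$. Put
$$S=(2eq)^w,\qquad t=\big\lceil q\,(S/\eta)^{1/(q-1)}\big\rceil.$$
Perform $t$ independent rounds of the following procedure.

> Map each literal $\ell$ independently to a uniform $h(\ell)\in[2qw]$. The *signature* of a term $T$ is the set $h(T)$. For each signature, keep the first term that has it.

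Let $G'$ consist of the terms kept in at least one round. Then $|G'|\le tS$ and $\mathbb E[\mu(G)-\mu(G')]\le\eta$.

*Proof.* There are at most $\sum_{i\le w}\binom{2qw}{i}\le S$ signatures, which bounds $|G'|$. Let $a(T)$ be the probability that $T$ is kept in a given round. Then $\sum_Ta(T)\le S$.

Let $\mathrm{first}(T)$ be the probability that $T$ is the first term satisfied by a uniform assignment. We claim that
$$\mathrm{first}(T)\le a(T)^q.\tag{4}$$
A solution can be lost only if its first satisfied term is never kept. So (4) implies that the expected loss is at most
$$\sum_Ta(T)^q(1-a(T))^t\le S\max_{a\ge0}a^{q-1}e^{-at}\le S\,(q/t)^{q-1}\le\eta.$$

To prove (4), fix $T$ and put $p=1/(2q)$. Call a variable *free* if it does not occur in $T$. Let $\mathcal G$ be the family of sets $T'\setminus T$, over all earlier terms $T'$ consistent with $T$. These are consistent sets of literals on the free variables. Define two probabilities:

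- $u$ is the probability that a uniform assignment satisfies no member of $\mathcal G$. Thus $\mathrm{first}(T)=2^{-|T|}u$.
- $v$ is the probability that a random set $Y$ contains no member of $\mathcal G$. Here $Y$ includes each literal on a free variable independently with probability $p$.

*Step 1: $a(T)\ge(1-p)^{|T|}v$.* Condition on the values of $h$ on $T$. Every other literal lands in $h(T)$ independently, with probability at most $p$.

With probability at least $(1-p)^{|T|}$, no negation of a literal of $T$ lands there. Independently, with probability at least $v$, no member of $\mathcal G$ lands entirely there. If both events occur, no earlier term $T'$ has $h(T')\subseteq h(T)$, so $T$ is kept.

*Step 2: $u\le v^q$.* Give each free variable $x$ the $2q$ slots $\{x,\neg x\}\times[q]$. Given a set of filled slots, let $Y_i$ be the set of literals $\ell$ for which $(\ell,i)$ is filled. Let $\mathcal E$ be the event that some $Y_i$ contains a member of $\mathcal G$. Compare two experiments.

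- In the first, every slot is filled independently with probability $p$. Then $\Pr[\mathcal E]=1-v^q$.
- In the second, every variable independently fills exactly one of its slots, chosen uniformly. The filled literals form a uniform assignment, so $\Pr[\mathcal E]\le1-u$.

Switch from the first experiment to the second one variable at a time. When switching $x$, condition on the slots of all other variables. If $\mathcal E$ already holds, the switch changes nothing.

Otherwise, recall that each member of $\mathcal G$ contains at most one literal on $x$. So there are $j$ particular slots of $x$, for some $j\ge0$, such that $\mathcal E$ holds exactly when at least one of them is filled. The switch changes this probability from $1-(1-p)^j$ to $jp$, which is no smaller. Hence $1-v^q\le1-u$.

Finally, $(1-p)^q\ge1/2$. The two steps give $a(T)^q\ge2^{-|T|}v^q\ge2^{-|T|}u$, which is (4). ∎

### 5.2 Reducing heavy terms to logarithmic width

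A term can be large relative to $\mu$ and still be very wide. We show that such terms fall into a few groups, each with a large common part. The algorithm uses the parity sketches of Kushilevitz, Ostrovsky and Rabani [15].

**Lemma 8.** Let $H\subseteq F$, and let $K\ge2$ be an integer such that $\mu(T)\ge\mu(H)/K$ for all $T\in H$. There is a number $w=O(\log K)$ for which the following holds. In time $N\cdot\mathrm{polylog}(NK)$, with probability at least $0.99$, we can partition $H$ into $K^{O(1)}\log(2m)$ groups. Each group has a *core* $C$ such that $C\subseteq T$ and $|T\setminus C|\le w$ for every $T$ in the group.

*Proof.* Put $D=2\lceil\log(2K^2)\rceil$ and $w=22D$.

**Centers.** For the analysis only, fix a maximal subfamily of $H$ with pairwise distances greater than $D$, and call its members centers. There are fewer than $2K$ centers. Otherwise $2K$ of them, with (1) and Bonferroni's inequality, would give
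$$\mu(H)\ge2K\cdot\frac{\mu(H)}K-\binom{2K}2\frac{\mu(H)}{2K^2}>\mu(H).$$
Assign each term of $H$ a center within distance $D$.

**Sketches.** To define one sketch bit, mark each literal independently with probability $\alpha=1/(20D)$. The bit of $T$ is the parity of its number of marked literals. Terms at distance $j$ get different bits with probability $(1-(1-2\alpha)^j)/2$. This is at most $0.05$ for $j\le D$ and at least $0.4$ for $j\ge20D$.

A sketch consists of $k$ independent bits. By Hoeffding's inequality, we can choose $k=O(\log K)$ so that each of the following has probability at most $1/(10K^2)$:

- a given term is *atypical*, meaning that its sketch differs from its center's sketch in more than $0.1k$ bits;
- two given centers at distance at least $20D$ are *confused*, meaning that their sketches differ in at most $0.2k$ bits.

**Leaders.** Proceed in rounds, with a fresh sketch each time. Among the remaining terms with each sketch value, choose a uniformly random *leader*. Every term within distance $w$ of its leader joins that leader and is removed. The widths in $H$ differ by at most $\log K$, so a round takes near-linear time.

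Let $T$ be a uniformly random remaining term and $T_0$ its leader. For every fixed sketch function, $T_0$ is also uniform among the remaining terms. So, except with probability at most $(2+2K^2)/(10K^2)\le1/2$, both terms are typical and no two centers are confused.

In that event, the sketches of their centers differ in at most $0.2k$ bits. The centers are then within distance $20D$, and $d(T,T_0)\le22D=w$.

Each round therefore at least halves the expected number of remaining terms. After $\lceil\log(100m)\rceil$ rounds none remain, with probability at least $0.99$. Each round creates at most $2^k=K^{O(1)}$ leaders.

**Cores.** Group the terms $T$ that joined a leader $T_0$ according to $C=T\cap T_0$. Then $|T\setminus C|\le w$. It remains to bound the number of groups per leader.

Choose one term $T$ from each group. Consider the assignments that satisfy $T$ and falsify every literal of $T_0\setminus C$. These conditions are consistent, so the assignments have measure at least $2^{-w}\mu(T)\ge2^{-w}\mu(H)/K$.

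Such an assignment satisfies exactly the literals $C$ of $T_0$. Different groups therefore give disjoint subsets of $U(H)$. Hence each leader has at most $2^wK=K^{O(1)}$ groups. ∎

### 5.3 Proof of Theorem 2

Compute $\hat\mu$ and assume (2). Let $H$ be the family of *heavy* terms, those with $\mu(T)\ge\varepsilon^2\hat\mu$. If $H$ is empty, apply Proposition 6 directly. Otherwise apply Lemma 8 with $K=\lceil2/\varepsilon^2\rceil$. This gives $M\le\varepsilon^{-O(1)}\log(2m)$ groups, with $w=O(\log(1/\varepsilon))$.

In each group, remove the core from every term, apply Lemma 7, and restore the core. Use the parameters
$$\eta=\frac{\varepsilon}{200\cdot2^wM},\qquad q=\lceil c/\delta^2\rceil,$$
where $c$ is a sufficiently large absolute constant. Let $F'$ consist of the kept heavy terms and all other terms of $F$. Run Proposition 6 on $F'$ with accuracy $\varepsilon/2$.

**Accuracy.** Every core satisfies $\mu(C)\le2^w\mu$. Its variables are disjoint from those of the remainders in its group. So the expected loss in one group is at most $2^w\mu\eta$, and
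$$\mathbb E[\mu-\mu(F')]\le\varepsilon\mu/200.$$
With probability at least $0.99$ we have $(1-\varepsilon/2)\mu\le\mu(F')\le\mu$. If Proposition 6 also succeeds, the output lies in $(1\pm\varepsilon)\mu$. The total failure probability is at most $0.13$.

**Time.** In Lemma 7 we have $S=\varepsilon^{-O(\log q)}$, and so
$$t\le2q\log(2m)\,\varepsilon^{-O((\log q)/q)}.$$
The choice of $c$ makes the last factor at most $\varepsilon^{-\delta}$. Also $q=O(\log^2(1/\varepsilon))$. Thus $t=\tilde O(\varepsilon^{-\delta})$.

One round over all groups costs $\tilde O(mw)$, so sparsification takes time $\tilde O(m\varepsilon^{-\delta})$. It keeps at most
$$MtS=\tilde O\big(\varepsilon^{-O(\log(1/\delta))}\big)$$
heavy terms. In the sum of Proposition 6, each of these contributes $O(1/\varepsilon)$, and every other term contributes $O(1)$. This gives the claimed bound, at which we stop the algorithm.

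For the last statement of the theorem, take $\delta=1/\log(1/\varepsilon)$, so that $\varepsilon^{-\delta}=2$. ∎

## 6. Transitive closure and matrix chains

A *sweep* takes a label for each vertex. It returns, for every vertex, the minimum label among the vertices it reaches, or alternatively among those that reach it. A sweep takes time $O(m)$: contract the strongly connected components and process them in topological order. Cohen's algorithm uses $O(\varepsilon^{-2})$ sweeps.

We use Cohen's estimates only as importance-sampling weights. This two-stage idea is due to Woodruff and Zhang [9], in their protocol for two matrices. The analysis below applies to arbitrary graphs and loses no logarithmic factor.

*Proof of Theorem 3.* For $v\in X$, let $r_v$ be the number of vertices of $Y$ reachable from $v$. We want $z=\sum_vr_v$. One sweep identifies the vertices with $r_v=0$, which we discard. If none remain, output $0$. Let $k=\lceil3/\varepsilon\rceil+2$.

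First perform $k$ sweeps. Each uses fresh independent exponential labels of rate $1$ on $Y$, and the label $\infty$ elsewhere. Let $\Gamma_v$ be the sum of the $k$ minima obtained at $v$. Each minimum is exponential with rate $r_v$, so $g_v=r_v\Gamma_v$ has the Gamma$(k,1)$ distribution. In particular,
$$\mathbb E g_v^2=k(k+1),\qquad \mathbb E g_v^{-2}=\frac1{(k-1)(k-2)}.$$

Next put $p_v=\Gamma_v^{-1}/\sum_u\Gamma_u^{-1}$. Draw $k$ vertices independently from $p$, and compute $r_v$ exactly for each with one sweep. Output the average $\tilde z$ of the values $r_v/p_v$.

Given the labels, each sampled value has mean $z$ and second moment
$$\sum_v\frac{r_v^2}{p_v}=\sum_{u,v}r_ur_v\frac{g_v}{g_u}.$$
Whatever the dependence between $g_u$ and $g_v$, the Cauchy–Schwarz inequality gives
$$\mathbb E\frac{g_v}{g_u}\le\sqrt{\frac{k(k+1)}{(k-1)(k-2)}}\le\frac k{k-2}.$$
Hence
$$\mathbb E(\tilde z-z)^2\le\frac{2z^2}{k(k-2)}\le\frac29\varepsilon^2z^2,$$
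and Chebyshev's inequality completes the proof.

Real labels are only a convenience. Changing each $\Gamma_v$ by a factor $1\pm O(1/k)$ still gives a second moment of $(1+O(1/k))z^2$. So numbers of $O(\log(m/\varepsilon))$ bits suffice, after increasing $k$ by a constant factor. ∎

**Proposition 9.**

(a) An algorithm for the problem of Theorem 3 that accesses the edges only through sweeps needs $\Omega(1/(\varepsilon\log(1/\varepsilon)))$ sweeps in the worst case.

(b) Fix $0<\alpha\le1$ and $0<\gamma\le\alpha/2$. Suppose the size of the transitive closure can be estimated for $\varepsilon=m^{-\alpha}$ in time $\tilde O(m^{1-\gamma}/\sqrt\varepsilon)$. Then, for every fixed $k$, directed $k$-cycles can be detected in randomized time $\tilde O(m^{2-\gamma})$.

The conclusion of (b), with $\gamma$ independent of $k$, would refute the $k$-Cycle hypothesis of fine-grained complexity. The case $\gamma=\alpha/2$ is near-linear time.

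*Proof.* (a) In the Gap-Hamming problem, two players hold $x,y\in\{0,1\}^{s\times s}$. They must distinguish Hamming distance at least $s^2/2+s$ from Hamming distance at most $s^2/2-s$. This requires $\Omega(s^2)$ bits of randomized communication [16].

Form the bipartite graph with $|X|=|Y|=s$ and an edge from $i\in X$ to $j\in Y$ when $x_{ij}\vee y_{ij}=1$. The Hamming distance equals $2z-|x|-|y|$. After the players exchange $|x|$ and $|y|$, an estimate of $z$ with $\varepsilon=1/(4s)$ solves the problem.

The players run the algorithm with shared randomness. To simulate a sweep, each sends, for every vertex, its neighbor of least label among that player's edges. This costs $O(s\log s)$ bits. So $\Omega(s/\log s)$ sweeps are needed.

(b) Following the color-coding method [17], color the vertices randomly with $\mathbb Z_k$, and keep only edges from a color $i$ to color $i+1$. A given $k$-cycle survives with probability $\Omega_k(1)$. Split each vertex $v$ of color $0$ into a source $v^+$ and a sink $v^-$. Then $v$ lies on a surviving $k$-cycle exactly when $v^+$ reaches $v^-$.

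Process the vertices of color $0$ in batches of at most $s=\lceil cm^{\alpha/2}\rceil$, for a small constant $c$. Put $t=\lceil m/s\rceil$. For each $v$ in the batch, give $v^+$ its own $t$ new in-neighbors and $v^-$ its own $t$ new out-neighbors. Pad the graph with isolated edges to size $\Theta(m)$.

Now add the edges $v^+\to v^-$ for all $v$ in the batch. The transitive closure grows by exactly $(t+1)^2$ for each such $v$ that is on no surviving $k$-cycle. Both closures have size $O(m^2)$, so their estimates have error $O(m^{2-\alpha})<t^2/4$. Two estimates therefore decide whether the batch meets a surviving $k$-cycle.

There are $O(m/s)$ batches. With logarithmically many repetitions of each estimate, the total time is $\tilde O((m/s)\,m^{1+\alpha/2-\gamma})=\tilde O(m^{2-\gamma})$. ∎

## 7. What remains open

The logarithmic factors in Theorem 1 and the constant in the exponent of Theorem 2 are large, and I make no claim about practical speed. I do not know whether DNF counting is possible in time $\tilde O(N+\varepsilon^{-2})$, or even $\tilde O(N)+\mathrm{poly}(1/\varepsilon)$. The results also do not cover formulas that have both arbitrary variable probabilities and unbounded width. For unrestricted transitive closure algorithms, a gap remains between the upper bound $m/\varepsilon$ and the conditional lower bound $m^{1-o(1)}/\sqrt\varepsilon$.
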